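\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\DeclareMathOperator\Rad{Rad}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\gen{\langle}{\rangle}
\newcommand*\Z{\mathbf{Z}}
\newcommand*\Zp{\mathbf{Z}_{(p)}}
\newcommand*\Fp{\mathbf{F}_p}
\title{Amenable hereditarily just infinite torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Just infinite groups are built from branch groups, simple groups and residually finite hereditarily just infinite groups.
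The first two classes contain many finitely generated amenable groups.
In the third, the only known ones were virtually cyclic.

For every prime $p$ and every $d\geq 2$, we construct a $d$-generated amenable $p$-group which is residually finite and hereditarily just infinite.
This answers a question of Grigorchuk.
Our groups satisfy an extreme form of the subgroup induction property: every finitely generated subgroup is finite or has finite index.
Moreover, any $d-1$ elements generate a finite subgroup, so we also obtain finitely generated amenable Engel groups that are not nilpotent.
\end{abstract}

\section{Introduction}
An infinite group is \emph{just infinite} if its non-trivial normal subgroups have finite index, and \emph{hereditarily just infinite} if every subgroup of finite index is just infinite.
Every infinite finitely generated group has a just infinite quotient.
By the work of Wilson~\cite{Wi} and Grigorchuk~\cite{Gr00}, the study of these quotients reduces to three classes: branch groups, simple groups, and residually finite hereditarily just infinite groups.

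Amenable groups are well represented in the first two classes.
The first contains the Grigorchuk group~\cite{Gr84}.
Infinite finitely generated simple amenable groups were found by Juschenko and Monod~\cite{JM}, and torsion ones by Nekrashevych~\cite{Ne}; a finitely presented example has recently been announced~\cite{OA}.
The third class contains $\Z$ and the infinite dihedral group.
Grigorchuk asked whether it contains a finitely generated group which is amenable but not elementary amenable, or even one of intermediate growth; see~\cite{Gr05,Gr14}.

Even torsion groups are hard to find in this class.
The first finitely generated ones are due to Ershov and Jaikin-Zapirain~\cite{EJ}.
They constructed residually finite analogues of Tarski monsters, namely infinite finitely generated residually finite $p$-groups in which every finitely generated subgroup is finite or of finite index.
Their construction goes through generalised Golod--Shafarevich groups, which are never amenable~\cite{Er}, and gives no way to make the limit amenable.
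The hereditarily just infinite torsion groups of Kionke and Schesler~\cite{KS} have positive first $\ell^2$-Betti number, so they are not amenable.

Some amenable branch groups satisfy a weaker form of the same dichotomy.
It follows from the \emph{subgroup induction property}, established by Grigorchuk and Wilson~\cite{GW} for the Grigorchuk group, by Garrido~\cite{Ga} for the Gupta--Sidki $3$-group, and by Francoeur and Leemann~\cite{FL} for all torsion GGS groups.
In these groups, the sections of a finitely generated subgroup at deep enough vertices are finite or of finite index.
One cannot avoid taking sections, since rigid stabilisers are finitely generated, infinite and of infinite index.

We adapt the method of~\cite{FL} to groups that do not branch, and obtain the dichotomy for the subgroups themselves.

\begin{theoremA}\label{thm:main}
Let $p$ be a prime and let $d\geq2$.
There exists an infinite $d$-generated residually finite $p$-group $G$ such that
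\begin{enumerate}[(i)]
\item $G$ is amenable,
\item $G$ is hereditarily just infinite,
\item every finitely generated subgroup of $G$ is finite or has finite index,
\item every subgroup of $G$ generated by $d-1$ elements is finite.
\end{enumerate}
\end{theoremA}

An infinite finitely generated torsion group is not elementary amenable~\cite{Ch}.
Hence (i) and (ii) answer Grigorchuk's question on amenability.
The question on intermediate growth is not settled here.

Groups satisfying (iv) go back to Golod~\cite{Go}.
For $d\geq3$ they are non-nilpotent \emph{Engel groups}: for all $g$ and $h$, some iterated commutator $[g,h,\dots,h]$ is trivial.
Finitely generated Engel branch groups were later constructed by Petschick~\cite{Pe}.
To our knowledge, no finitely generated non-nilpotent Engel group was known to be amenable.

\begin{corollaryA}\label{cor:main}
The group $G$ of Theorem~\ref{thm:main} is subgroup separable, its subgroups of infinite index are locally finite, and its maximal subgroups have index~$p$.
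If $d\geq3$, it is an amenable Engel group which is not nilpotent.
\end{corollaryA}

Let us explain what we take from~\cite{FL}.
There, subgroups are sorted by their image in the abelianisation.
A subgroup with full image is the whole group.
For the others, one passes to a level stabiliser, rewrites its Schreier generators by the wreath recursion, and continues until they have length at most one.
We follow this plan, with graph products in place of the direct products of the wreath recursion.
The elements of length one are then those supported on a clique.
Since we choose the graph anew at each level, we can shorten any small enough family of words by adding edges.
We keep the graphs sparse, so that the construction can go on.

Several other ingredients are borrowed.
Our first recursion is a partially commutative Magnus embedding~\cite{Ma}; geometrically, it records the hyperplanes crossed by a path, as in~\cite{HW}.
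The use of abelian covers that are large compared with the relations comes from Baumslag and Pride~\cite{BP}.
Residually finite torsion groups were obtained as limits of large groups in~\cite{OO}, and amenability of a direct limit was secured one scale at a time in~\cite{OOS}.
Treating the subgroups one after another is also the scheme of~\cite{EJ}.

\paragraph{Organisation}
Section~\ref{sec:reminders} fixes notation and collects some facts on graph products and modules.
Section~\ref{sec:dichotomy} shows how hereditarily just infinite groups arise from property~(iii).
Section~\ref{sec:construction} contains the construction and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Reminders on graph products and modules}\label{sec:reminders}
The prime $p$ is fixed throughout.
The letter $m$ denotes a power of $p$, and $\Zp$ is the ring of rational numbers with denominator prime to $p$.
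We write $[g,h]=ghg^{-1}h^{-1}$.

Graphs have neither loops nor multiple edges, and we identify a graph with its vertex set.
The \emph{right-angled Artin group} $A(\Lambda)$ has a generator $y_u$ for each $u\in\Lambda$, and a relation $[y_u,y_v]=1$ for each edge $\{u,v\}$.
It is torsion-free.
Adding the relations $y_u^p=1$ gives a group $W(\Lambda)$, whose abelianisation is the vector space $\Fp[\Lambda]$ with basis $\Lambda$.
If $Y\subseteq\Lambda$ is a clique, the \emph{clique subgroup} $\gen{y_u\mid u\in Y}$ of $W(\Lambda)$ injects into $\Fp[\Lambda]$.
A group acting on $\Lambda$ acts on all these groups by permuting the generators.

\begin{notation}\label{not:cover}
Let $P$ be a finite $p$-group acting on a finite graph $\Lambda$.
Put $T_m=(\Z/m\Z)^\Lambda$ and $T_\infty=\Zp^\Lambda$.
We write these groups multiplicatively, with standard basis $(t_u)_{u\in\Lambda}$.
For $n\in\{m,\infty\}$, let $T_{n,u}\leq T_n$ consist of the vectors supported on the neighbours of $u$.

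The graph $\Lambda_n$ has vertices $[u,t]=(u,tT_{n,u})$, where $u\in\Lambda$ and $t\in T_n$.
We say that $[u,t]$ lies \emph{over} $u$.
For every $t\in T_n$ and every edge $\{u,v\}$ of $\Lambda$, we join $[u,t]$ to $[v,t]$.
The group $P_n=T_n\rtimes P$ acts on $\Lambda_n$, by $s[u,t]=[u,st]$ for $s\in T_n$ and $g[u,t]=[gu,gtg^{-1}]$ for $g\in P$.
\end{notation}

If all degrees in $\Lambda$ are less than $D$, then $\abs{T_{m,u}}\leq m^D$.
In this case the degrees in $\Lambda_m$ are less than $Dm^D$, and the vertex stabilisers in $P_m$ have order at most $\abs Pm^D$.

\begin{lemma}\label{lem:recursions}
There are homomorphisms, equal to the identity on $P$, given by
\begin{align*}
\theta_n\colon A(\Lambda)\rtimes P&\to W(\Lambda_n)\rtimes P_n,& y_u&\mapsto y_{[u,1]}t_u,\\
\eta\colon W(\Lambda)\rtimes P&\to A(\Lambda_p)\rtimes P_p,& y_u&\mapsto y_{[u,1]}t_uy_{[u,1]}^{-1}.
\end{align*}
\end{lemma}
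\begin{proof}
If $u$ and $v$ are adjacent, then $t_u$ fixes $[v,1]$ and $t_v$ fixes $[u,1]$.
So each of $y_{[u,1]}$, $t_u$ commutes with each of $y_{[v,1]}$, $t_v$.
Both formulas are $P$-equivariant, and $\eta(y_u)$ has order $p$.
\end{proof}

We will also need two standard lemmas from commutative algebra.

\begin{lemma}\label{lem:lattice}
Let $J\leq\Zp^n$ be a finitely generated subgroup of rank $k$, and let $\widetilde J$ be its $\Zp$-span.
\begin{enumerate}[(i)]
\item There is a power $q$ of $p$ such that $J\cap m\Zp^n\leq(m/q)J$ for all $m\geq q$.
Thus the image of $J$ modulo $m$ has order between $(m/q)^k$ and $m^k$.
\item A vector outside $\widetilde J$ lies outside $\widetilde J+m\Zp^n$ for all large $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the theorem of elementary divisors to $\widetilde J\leq\Zp^n$, and note that $J\cap p^i\widetilde J=p^iJ$ for all $i$.
\end{proof}

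\begin{lemma}\label{lem:krull}
Let $J$ be free abelian of finite rank, and let $I$ be the augmentation ideal of $R=\Fp[J]$.
Let $E\neq0$ be a finitely generated $R$-module of Krull dimension $c$, on which every element of $1+I$ acts injectively.
\begin{enumerate}[(i)]
\item There is $\delta>0$ such that $\dim_{\Fp}E/I^jE\geq\delta j^c$ for all large $j$.
\item $E$ is finitely generated over $\Fp[J_0]$ for some $J_0\leq J$ of rank at most $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
The associated primes of $E$ avoid $1+I$, so they are contained in $I$.
All maximal ideals of an affine domain have the same height.
Hence the localisation $E_I$ has dimension $c$, and (i) follows from the Hilbert--Samuel theorem~\cite[Chapters 12 and 13]{Ei}.

Part (ii) is Noether normalisation.
If the rank of $J$ exceeds $c$, some $f\neq0$ annihilates $E$.
Choose a surjection $J\to\Z$ which is injective on the support of $f$, and let $J_1$ be its kernel.
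As a Laurent polynomial in one variable over $\Fp[J_1]$, the element $f$ has invertible extreme coefficients.
So $R/(f)$ is a finite module over $\Fp[J_1]$.
Therefore $E$ is a finitely generated $\Fp[J_1]$-module, still of dimension $c$, and we repeat the argument.
\end{proof}

\section{The subgroup dichotomy}\label{sec:dichotomy}
\subsection{Definitions and first properties}
\begin{definition}
A finitely generated group satisfies the \emph{subgroup dichotomy} if each of its finitely generated subgroups is finite or has finite index.
\end{definition}
For a group acting on a rooted tree, this is the weak subgroup induction property of~\cite{FL}, with the extra requirement that the root alone can serve as the transversal for every infinite finitely generated subgroup.
The dichotomy passes to quotients, and it forces subgroups of infinite index to be locally finite.

We write $\Rad(\Gamma)$ for the largest locally finite normal subgroup of a group~$\Gamma$.
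It is characteristic, and $\Rad(\Gamma/\Rad(\Gamma))=1$ because local finiteness is preserved by extensions.

\subsection{Consequences of the subgroup dichotomy}
The arguments in this subsection are of a known kind; compare~\cite{EJ} and the treatment of dense subgroups in~\cite{FL}.
Let $\Gamma$ be a finitely generated $p$-group which satisfies the subgroup dichotomy and has arbitrarily large finite quotients.

\begin{lemma}\label{lem:closure}
If $L\leq\Gamma$ has infinite index, then so does its closure in the profinite topology.
\end{lemma}
\begin{proof}
Suppose that the closure $K$ has finite index.
Then $\Phi=K^p[K,K]$ has finite index too, so $L_0\Phi=K$ for some finitely generated $L_0\leq L$.
The finite quotients of $K$ are $p$-groups, and therefore $L_0$ maps onto each of them.
These quotients are arbitrarily large, whereas $L_0$ is finite, a contradiction.
\end{proof}

\begin{proposition}\label{prop:hji}
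The group $G=\Gamma/\Rad(\Gamma)$ is infinite, residually finite and hereditarily just infinite.
\end{proposition}
\begin{proof}
As $\Gamma$ is infinite and finitely generated, $\Rad(\Gamma)$ has infinite index.
Its closure is normal and, by Lemma~\ref{lem:closure}, locally finite.
Hence $\Rad(\Gamma)$ is closed, and $G$ is infinite and residually finite.

Let $K\leq G$ have finite index, let $K_0$ be its normal core, and let $L\trianglelefteq K$ have infinite index.
We have $\Rad(K_0)\leq\Rad(G)=1$.
Both $L\cap K_0$ and the centre of $K_0$ are locally finite and normal in $K_0$, so both are trivial.
The first fact shows that $L$ centralises $K_0$.
The second shows that the centraliser of $K_0$ is a finite normal subgroup of $G$, hence trivial.
Thus $L=1$.
\end{proof}

\section{The subgroup dichotomy for amenable groups}\label{sec:construction}
Let $F$ be a free group of rank $d\geq2$ with a fixed basis.
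We will construct a sequence of quotients of $F$, each of which settles the fate of one subgroup.

\subsection{General facts about models}
\begin{definition}
A \emph{model} is a homomorphism $\psi\colon F\to A(\Lambda)\rtimes P$, not necessarily surjective, where $P$ is a finite $p$-group acting on a finite graph $\Lambda$.
We attach to it the following data.
\begin{enumerate}[(i)]
\item $N(\psi)=\psi^{-1}(A(\Lambda))$.
For $g\in N(\psi)$, we write $\bar g$ for the image of $\psi(g)$ in the abelianisation $\Z^\Lambda\leq T_\infty$.
\item For $H\leq F$, $r_\psi(H)$ is the rank of the image of $H\cap N(\psi)$ in $\Z^\Lambda$.
We put $r(\psi)=r_\psi(F)$.
\item $D(\psi)$ is the least $D\geq1$ such that all degrees in $\Lambda$ are less than $D$, and such that $H\cap N(\psi)$ can be generated by $D$ elements whenever $H\leq F$ can be generated by $d-1$ elements.
\end{enumerate}
The model is \emph{sparse} if $r(\psi)\geq10D(\psi)$.
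A \emph{refinement} of $\psi$ is a sparse model $\psi'$ with $\ker\psi\leq\ker\psi'$ and $N(\psi')\lneq N(\psi)$.
\end{definition}
The subgroup $N(\psi)$ plays the role of a level stabiliser.
A refinement of a refinement is again a refinement.
We will often use that a subgroup of index $n$ in a $k$-generated group is generated by $kn$ elements.

\begin{lemma}\label{lem:start}
There exists a sparse model.
\end{lemma}
\begin{proof}
Take $m\geq10$ and $P=F/F^m[F,F]$.
Let $\Lambda$ be the graph without edges whose vertices are the edges of the Cayley graph of $P$.
Send a basis element $x$ to $y_{e_x}x$, where $e_x$ is the edge from $1$ to $x$.
The image of $N(\psi)$ in $\Z^\Lambda$ is the cycle space of the Cayley graph, so $r(\psi)=1+(d-1)m^d$.
Any $d-1$ elements of $P$ generate a subgroup of order at most $m^{d-1}$, so $D(\psi)\leq(d-1)m^{d-1}$.
\end{proof}

\begin{notation}\label{not:model}
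Until the proof of Theorem~\ref{thm:main}, we fix a sparse model $\psi$ and abbreviate its data to $N$, $r$ and $D$.
Put $V=\Fp[\Lambda_\infty]$ and $V_m=\Fp[\Lambda_m]$.
Composing $\psi$ with $\theta_\infty$ or $\theta_m$, and abelianising the graph product, we get
\[
\lambda\colon F\to V\rtimes P_\infty,\qquad \lambda_m\colon F\to V_m\rtimes P_m.
\]
The group $\lambda(F)$ is virtually metabelian, and $\lambda_m(F)$ is a finite $p$-group.
We have $\lambda_m=\pi_m\lambda$, where $\pi_m$ is induced by reduction modulo $m$.
Let $N_m=\lambda_m^{-1}(V_m)$, which is the kernel of $N\to T_m$.
For $H\leq F$, put
\[
M_H=\lambda(H)\cap V,\qquad \rho_m(H)=\dim_{\Fp}\lambda_m(H\cap N_m).
\]
Write $M=M_F=M_N$, and note that $\pi_m(M_H)\leq\lambda_m(H\cap N_m)$.

The \emph{$u$-component} of a vector of $V$ or $V_m$ is its part supported over $u\in\Lambda$.
The vertex $u$ is \emph{active} if some element of $M$ has a non-zero $u$-component.
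For $H\leq N$, let $r_u(H)$ be the rank of the image of $\bar H$ in $T_\infty/T_{\infty,u}$.
Then $r_u(N)\geq r-D$.
\end{notation}

All asymptotic statements refer to $m\to\infty$ through powers of $p$.
The implied constants, and the positive constants denoted by $\delta$, may depend on anything except $m$.

\begin{lemma}\label{lem:active}
There exists an active vertex.
If $u$ is active, the $u$-components of the elements of $\lambda_m(N_m)$ span a space of dimension at least $\delta m^{r_u(N)}$ for large $m$.
In particular, $\rho_m(F)\geq\delta m^{r-D}$ for large $m$.
\end{lemma}
\begin{proof}
Choose $r$ coordinates on which $\bar N$ projects with rank $r$.
Since $r>D$, two of them, $u$ and $v$, are not adjacent.
There are $a\geq1$ and $g,h\in N$ such that the $(u,v)$-coordinates of $\bar g$ and $\bar h$ are $(a,0)$ and $(0,a)$.

Let $w\in\{u,v\}$.
Taking the $w$-component and setting $t_x=1$ for all $x\neq u,v$ gives a cocycle $c_w\colon A(\Lambda)\to\Fp[t_u^{\pm1},t_v^{\pm1}]$.
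It sends $y_w$ to $1$ and the other generators to $0$.
Two cocycles that agree on generators are equal, so, omitting $\psi$ from the notation,
\[
(t_u-1)c_u(g)+(t_v-1)c_v(g)=t_u^a-1.
\]
If $\lambda(g)$ and $\lambda(h)$ commuted, we would have $(1-t_v^a)c_w(g)=(1-t_u^a)c_w(h)$.
Then $t_u^a-1$ would divide both $c_u(g)$ and $c_v(g)$, and the displayed identity would put $1$ in the ideal $(t_u-1,t_v-1)$.
Therefore $\lambda([g,h])$ is a non-zero element of $M$.

Now let $\mu\neq0$ be the $u$-component of an element of $M$, with support of size $s$.
For large $m$ we have $\pi_m(\mu)\neq0$.
The supports of the $N$-translates of $\pi_m(\mu)$ cover an $N$-orbit in $\Lambda_m$, which has at least $\delta m^{r_u(N)}$ points by Lemma~\ref{lem:lattice}.
A maximal linearly independent family of translates still covers this orbit, so it has at least $\delta m^{r_u(N)}/s$ members.
\end{proof}

The recursion $\theta_m$ takes us from a group $A(\cdot)$ to a group $W(\cdot)$.
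The next lemma shows that $\eta$ brings us back with little loss.

\begin{lemma}\label{lem:return}
Let $Q$ be a finite $p$-group acting on a finite graph $\Delta$ with degrees less than $D'$, and let $\varphi\colon F\to W(\Delta)\rtimes Q$ be a homomorphism.
Suppose that the image $U$ of $K=\varphi^{-1}(W(\Delta))$ in $\Fp[\Delta]$ has dimension $\rho\geq1$.
Then the model $\eta\varphi$ satisfies $r(\eta\varphi)\geq p^{\rho-D'}-p$.
\end{lemma}
\begin{proof}
We use Notation~\ref{not:cover} for $\Delta$, and identify $T_p$ with $\Fp[\Delta]$.
Then $N(\eta\varphi)$ is the kernel of $K\to U$, and its image in $\Z[\Delta_p]$ is a $U$-module $X$.
We will bound from below the number of characters of $U$ that occur in $\mathbf C\otimes X$.

Choose $u\in\Delta$ whose coordinate function $\alpha\colon T_p\to\Fp$ does not vanish on~$U$.
Consider the linear forms $\beta\colon T_p\to\Fp$ with $\beta(t_u)=1$ and $\beta(T_{p,u})=0$.
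They form an affine subspace of codimension at most $D'$, so they have at least $p^{\rho-D'}$ distinct restrictions to $U$.
At most $p$ of these restrictions are multiples of $\alpha|_U$.
Fix a $\beta$ whose restriction is not, and put $\chi=\zeta^\beta$ with $\zeta=e^{2\pi i/p}$.
We also view $\alpha$, $\beta$ and $\chi$ as functions on $W(\Delta)$.

Define $\ell\colon\Z[\Delta_p]\to\Z[\zeta]$ by sending $[u,t]$ to $\chi(t)$ and the vertices not over $u$ to $0$.
Then $\ell(t\nu)=\chi(t)\ell(\nu)$.
Through $\eta$, the map $\ell$ gives a $\chi$-cocycle on $W(\Delta)$ that sends $y_u$ to $1-\zeta$ and the other generators to $0$.
Write this cocycle as $(1-\zeta)c$.
Then $c$ has values in $\Z[\zeta]$ and reduces to $\alpha$ modulo $1-\zeta$.
It follows that
\[
\frac{c([g,h])}{1-\zeta}=\frac{1-\chi(h)}{1-\zeta}c(g)-\frac{1-\chi(g)}{1-\zeta}c(h)\equiv\beta(h)\alpha(g)-\beta(g)\alpha(h)
\]
modulo $1-\zeta$.
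By the choice of $\beta$, this is non-zero for some $g,h\in\varphi(K)$.
Since $[K,K]\leq N(\eta\varphi)$, we get $\ell(X)\neq0$.
So $\chi|_U$ occurs in $\mathbf C\otimes X$.
\end{proof}

\subsection{Length reduction in models}
For a finite set $\Sigma\subseteq F$, let $\norm\Sigma$ be the sum of the word lengths of its elements.
The following proposition is our main tool.
Its proof moves all the words of $\Sigma$ into a single clique subgroup.

\begin{proposition}\label{prop:reduction}
Let $0\leq e\leq r/4$.
For each large $m$, let $\Sigma_m\subseteq N_m$ be a finite set, and suppose that $\norm{\Sigma_m}=O(m^e)$.
Then, for all large $m$, there is a refinement $\psi_m$ of $\psi$ such that
\begin{enumerate}[(i)]
\item $N(\psi_m)=\ker\lambda_m$,
\item elements of $\gen{\Sigma_m}$ with the same image under $\lambda_m$ have the same image under $\psi_m$; in particular, $\psi_m(\gen{\Sigma_m})$ is finite and abelian,
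\item $\log_p r(\psi_m)\geq\rho_m(F)-O(m^{D+2e})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Under $\theta_m\psi$, a basis element of $F$ becomes a product of boundedly many generators of $W(\Lambda_m)$ and one element of $P_m$.
Hence there is $Y\subseteq\Lambda_m$ with $\abs Y=O(m^e)$ such that $\theta_m\psi(\Sigma_m)\subseteq\gen{y_\omega\mid\omega\in Y}$.

Let $\Delta$ be obtained from $\Lambda_m$ by making $gY$ a clique for every $g\in P_m$.
A given vertex belongs to $gY$ for at most $\abs Y\abs Pm^D$ elements $g$.
So the degrees in $\Delta$ are less than
\[
D'=Dm^D+\abs Pm^D\abs Y^2=O(m^{D+2e}).
\]
Let $\varphi\colon F\to W(\Delta)\rtimes P_m$ be induced by $\theta_m\psi$, and put $\psi_m=\eta\varphi$.
Adding edges does not change the abelianisation $\Fp[\Delta]=V_m$.
This gives (i), and shows that $N(\psi_m)\lneq N$.
Clearly $\ker\psi\leq\ker\psi_m$.
Part (ii) holds because $\varphi(\gen{\Sigma_m})$ lies in a clique subgroup, which injects into $V_m$.

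By Lemma~\ref{lem:return}, $r(\psi_m)\geq p^{\rho_m(F)-D'}-p$.
As $D+2e\leq\frac35r<r-D$, Lemma~\ref{lem:active} shows that $\rho_m(F)/m^{D+2e}$ tends to infinity.
This gives (iii).

It remains to check that $\psi_m$ is sparse.
The degrees in $\Delta_p$ are less than $D'p^{D'}$.
If $H$ is generated by $d-1$ elements, then $H\cap N$ is generated by $D$ elements, and its image in $T_m$ has order at most $m^D$.
So $H\cap N_m$ is generated by $Dm^D\leq D'$ elements.
Its image in $V_m$ has order at most $p^{D'}$, and hence $H\cap\ker\lambda_m$ is generated by $D'p^{D'}$ elements.
Thus $\log_pD(\psi_m)=O(m^{D+2e})$, and $r(\psi_m)/D(\psi_m)$ tends to infinity.
\end{proof}

We record three applications.
For a group $\Gamma$ given as a quotient of $F$, call a probability measure $\xi$ on $\Gamma$ \emph{$\varepsilon$-invariant} if $\norm{x\xi-\xi}_1\leq\varepsilon$ for every basis element $x$.
The image of such a measure in a quotient of $\Gamma$ is again $\varepsilon$-invariant.

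\begin{lemma}\label{lem:folner}
For every $\varepsilon>0$, there is a refinement $\psi'$ of $\psi$ such that $\psi'(F)$ carries an $\varepsilon$-invariant probability measure.
\end{lemma}
\begin{proof}
The group $\lambda(F)$ is amenable.
So it has a non-empty finite subset $\Phi$ with $\abs{x\Phi\setminus\Phi}\leq\varepsilon\abs\Phi/2$ for every basis element $x$.
Choose a lift $s(\phi)\in F$ of each $\phi\in\Phi$.
Let $\Sigma$ consist of the elements $s(x\phi)^{-1}xs(\phi)$ with $\phi,x\phi\in\Phi$.
This is a finite subset of $\ker\lambda$, so Proposition~\ref{prop:reduction} with $e=0$ gives a refinement that kills it.
The image of the uniform measure on $s(\Phi)$ is then $\varepsilon$-invariant.
\end{proof}

\begin{lemma}\label{lem:smallrank}
Let $H\leq F$ be finitely generated with $r_\psi(H)\leq r/8$.
Then $\psi'(H)$ is finite for some refinement $\psi'$ of $\psi$.
\end{lemma}
\begin{proof}
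Put $k=r_\psi(H)$.
The subgroup $H\cap N_m$ has index $O(m^k)$ in $H$.
It therefore has $O(m^k)$ Schreier generators, each of length $O(m^k)$.
Apply Proposition~\ref{prop:reduction} to these generators, with $e=2k$.
\end{proof}

\begin{lemma}\label{lem:largecodim}
Let $H\leq F$ be finitely generated with $\rho_m(F)-\rho_m(H)\geq\delta m^{D+1}$ for large $m$.
Then $\psi'(H)$ is finite for some refinement $\psi'$ of $\psi$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:reduction} with $\Sigma_m=\emptyset$ and $e=0$.
The index of $H\cap N(\psi_m)$ in $H$ is at most $\abs{P_m}p^{\rho_m(H)}$, so $r_{\psi_m}(H)\leq p^{\rho_m(H)+O(\log m)}$.
On the other hand, $r(\psi_m)\geq p^{\rho_m(F)-O(m^D)}$.
For large $m$, Lemma~\ref{lem:smallrank} therefore applies to $H$ and the sparse model $\psi_m$.
\end{proof}

\subsection{Proof of the subgroup dichotomy}
Fix a finitely generated subgroup $H\leq N$.
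We will show that either Lemma~\ref{lem:largecodim} applies to $H$, or $H$ acquires finite index in a refinement.

Let $\widetilde H\leq T_\infty$ be the $\Zp$-span of $\bar H$.
Consider a finitely generated group $J$ with $\bar H\leq J\leq\widetilde H$.
It has the same image as $H$ in every $T_m$.
Let $I$ be the augmentation ideal of $R=\Fp[J]$, and define
\[
L=\{\nu\in RM\mid f\nu\in RM_H\text{ for some }f\in1+I\},\qquad E=RM/L.
\]
Here $RM$ and $RM_H$ are the $R$-submodules of $V$ generated by $M$ and $M_H$.
The elements of $1+I$ act injectively on $E$.

\begin{lemma}\label{lem:classification}
At least one of the following holds.
\begin{enumerate}[(I)]
\item $\rho_m(F)-\rho_m(H)\geq\delta m^{D+1}$ for large $m$.
\item $M$ is a finitely generated $\bar H$-module, and $J$ can be chosen so that $E$ is finitely generated over $\Fp[J_0]$ for some $J_0\leq J$ of rank at most $D$.
\end{enumerate}
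\end{lemma}
\begin{proof}
Since $H$ is finitely generated, the $V$-coordinates of the elements of $\lambda(H)$ are all supported on one finite union of $\bar H$-orbits in $\Lambda_\infty$.
The same holds for $N$ and $\bar N$.

Suppose that $r_u(H)<r_u(N)$ for some active $u$.
The $u$-components of the elements of $\lambda_m(H\cap N_m)$ are then supported on a set of $O(m^{r_u(N)-1})$ points.
By Lemma~\ref{lem:active}, $\rho_m(F)-\rho_m(H)\geq\delta m^{r_u(N)}$ for large $m$.
As $r_u(N)\geq r-D\geq D+1$, we are in case (I).

We may thus assume that $r_u(H)=r_u(N)$ for every active $u$.
Every $\bar N$-orbit over an active vertex then splits into finitely many $\bar H$-orbits.
So $M\leq\Fp[\bar HY]$ for a finite set $Y\subseteq\Lambda_\infty$.
As $\Fp[\bar H]$ is Noetherian, $M$ is a finitely generated $\bar H$-module.
Choose $J$ so large that two points of $Y$ in the same $\widetilde H$-orbit are in the same $J$-orbit.
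If $E$ is zero or has Krull dimension at most $D$, then Lemma~\ref{lem:krull}(ii) puts us in case (II).

Assume finally that $E$ has dimension at least $D+1$.
Let $V'=\Fp[JY]$, a finitely generated $R$-module containing $RM$.
By Lemma~\ref{lem:lattice}(ii), distinct $J$-orbits in $JY$ have disjoint images in $\Lambda_m$ for large $m$.
Next, apply Lemma~\ref{lem:lattice}(i) to the images of $J$ in the groups $T_\infty/T_{\infty,u}$.
It gives a power $q$ of $p$ such that two points of one orbit with the same image differ by $z^{m/q}$ for some $z\in J$.
Since $z^{m/q}-1=(z-1)^{m/q}$, we obtain $V'\cap\ker\pi_m\leq I^{m/q}V'$.
By the Artin--Rees lemma~\cite[Chapter 5]{Ei}, there is a constant $j$ such that, for large $m$,
\[
RM\cap\ker\pi_m\leq I^{m/q-j}RM.
\]
Now $\pi_m(RM)=\pi_m(M)$ and $M_H\leq L$.
Using Lemma~\ref{lem:krull}(i), we get
\[
\dim\pi_m(M)/\pi_m(M_H)\geq\dim E/I^{m/q-j}E\geq\delta m^{D+1}.
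\]
The group $\lambda_m(H\cap N_m)/\pi_m(M_H)$ is a quotient of a subgroup of $\bar H$, so its dimension is at most $\abs\Lambda$.
As $\pi_m(M)\leq\lambda_m(N_m)$, we are again in case (I).
\end{proof}

In case (II), we need to show that $H$ has finite index using only few and short relations of the finite group $\lambda_m(F)$.
The Frobenius map makes this possible, because it does not increase the number of terms of an element of $R$.

\begin{lemma}\label{lem:finiteindex}
In case (II) of Lemma~\ref{lem:classification}, there is a refinement $\psi'$ of $\psi$ such that $\psi'(H)$ has finite index in $\psi'(F)$.
\end{lemma}
\begin{proof}
We first make some choices that do not depend on $m$.
Let $S$ and $X$ be finite symmetric generating sets of $H$ and $N$.
Choose $g_1,\dots,g_l\in N$ such that the elements $\nu_i=\lambda(g_i)$ generate the $\bar H$-module $M$, and put $H_1=\gen{H,g_1,\dots,g_l}$.
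The group $\lambda(H_1)=\lambda(H)M$ is normal in $\lambda(N)$, with abelian quotient.
So, for $x,x'\in X$ and $g\in S\cup\{g_1,\dots,g_l\}$, the elements $xgx^{-1}$ and $[x,x']$ lie in $H_1\ker\lambda$.
Hence there is a finite set $\Sigma^0\subseteq\ker\lambda$ with the following property: in any quotient of $F$ that kills $\Sigma^0$, the image of $H_1$ is normal in the image of $N$, with abelian quotient.

Extend $\nu_1,\dots,\nu_l$ to a family $\nu_1,\dots,\nu_k\in RM$ whose image generates $E$ over $\Fp[J_0]$.
For $s\in S$ and $i\leq k$, write
\begin{equation}\label{eq:rewrite}
\bar s\nu_i=\sigma_{s,i}+\sum_{j=1}^ka_{s,i,j}\nu_j,\qquad \sigma_{s,i}\in L,\quad a_{s,i,j}\in\Fp[J_0].
\end{equation}
Choose one $f\in1+I$ such that $f\sigma_{s,i}\in RM_H$ for all $s$ and $i$.

Now let $m=p^n$.
For $z\in J$, choose $h_z\in H$ with the same image as $z$ in $T_m$.
We do this so that $h_z$ depends only on that image, has length $O(m)$ uniformly in $z$, and equals $1$ for $z=1$.
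For $w\in N_m$ and $a=\sum a_zz\in R$ with $0\leq a_z<p$, put
\[
a*w=\prod_zh_zw^{a_z}h_z^{-1},
\]
the factors being taken in any order.
Then $\lambda_m(a*w)=a\lambda_m(w)$.
If $a$ has a bounded number of terms and $w$ has length $O(m)$, then $a*w$ has length $O(m)$.
Consequently, for each fixed $\nu\in RM$ there is $w(\nu)\in N_m$ of length $O(m)$ with $\lambda_m(w(\nu))=\pi_m(\nu)$.
We take $w(\nu_i)=g_i$ for $i\leq l$.
In the same way, for each fixed $\nu\in RM_H$ there is such a word $h(\nu)$ in $H\cap N_m$.

Put $f_j=f^{p^j}$.
The number of terms of $f_j$ and of $f_j^{p-1}$ is bounded independently of $j$.
Let $\Sigma_m$ consist of
\begin{enumerate}[(a)]
\item the elements of $\Sigma^0$, and $x^m$ for $x\in X$;
\item for each $\sigma=\sigma_{s,i}$ and $0\leq j\leq n$, the words
\[
w(\sigma),\qquad h(f\sigma),\qquad f_j*w(\sigma),\qquad f_j^{p-1}*(f_j*w(\sigma));
\]
\item for $z\in J_0$, $s\in S$ and $i\leq k$, the words
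\[
z*w(\nu_i),\qquad s\bigl(z*w(\nu_i)\bigr)s^{-1},\qquad z*w(\sigma_{s,i}).
\]
\end{enumerate}
This is a set of $O(\log m+m^D)$ elements of $N_m$, each of length $O(m)$.
As $D+1\leq r/4$, Proposition~\ref{prop:reduction} applies with $e=D+1$.
Fix a large $m$ and put $\psi'=\psi_m$.
Write $K=\psi'(H)$ and $C=\psi'(\gen{\Sigma_m})$, so that $C$ is finite and abelian.
We will use Proposition~\ref{prop:reduction}(ii) repeatedly.

We claim that $\psi'(w(\sigma))\in K$ for each $\sigma=\sigma_{s,i}$.
Put $w_j=f_j*w(\sigma)$.
The words $w_0$ and $h(f\sigma)$ have the same image under $\lambda_m$, hence under $\psi'$, so $\psi'(w_0)\in K$.
Likewise, $\psi'(w_{j+1})=\psi'(f_j^{p-1}*w_j)$ is a product of $K$-conjugates of $\psi'(w_j)$.
By induction, $\psi'(w_n)\in K$.
Finally, $f_n=f^m$ acts as the identity on $V_m$, because $f\in1+I$ and $T_m$ has exponent $m$.
So $\psi'(w(\sigma))=\psi'(w_n)$, which proves the claim.

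Let $B\leq C$ be generated by the elements $\psi'(z*w(\nu_i))$ with $z\in J_0$ and $i\leq k$.
Multiplying~\eqref{eq:rewrite} by $z$ and applying $\pi_m$, we find
\[
\psi'\bigl(s(z*w(\nu_i))s^{-1}\bigr)\in\psi'\bigl(z*w(\sigma_{s,i})\bigr)B\subseteq(K\cap C)B,
\]
where the inclusion follows from the claim.
Since $(K\cap C)B$ is a subgroup, we get $\psi'(s)B\psi'(s)^{-1}\subseteq KB$.
Thus $KB\psi'(s)^{-1}\subseteq KB$ for all $s\in S$.
The set $KB$ is therefore stable under right multiplication by $K$ and by $B$.
So it is a subgroup, in which $K$ has index at most $\abs B$.

This subgroup contains $\psi'(H_1)$.
By (a), the quotient $\psi'(N)/\psi'(H_1)$ is abelian and generated by finitely many elements of finite order, so it is finite.
Hence $K$ has finite index in $\psi'(N)$, and thus in $\psi'(F)$.
\end{proof}

\begin{proposition}\label{prop:alternative}
Let $\psi$ be a sparse model and let $H\leq F$ be finitely generated.
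There is a refinement $\psi'$ of $\psi$ such that $\psi'(H)$ is finite or has finite index in $\psi'(F)$.
If $H$ is generated by $d-1$ elements, we can require $\psi'(H)$ to be finite.
\end{proposition}
\begin{proof}
For the first assertion, apply Lemma~\ref{lem:classification} to $H\cap N$, and conclude by Lemma~\ref{lem:largecodim} or Lemma~\ref{lem:finiteindex}.
For the second, we have $r_\psi(H)\leq D\leq r/8$, so Lemma~\ref{lem:smallrank} applies.
\end{proof}

We can now assemble the group.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
List the finitely generated subgroups of $F$ as $H_1,H_2,\dots$, and let $\psi^{(0)}$ be the model of Lemma~\ref{lem:start}.
Given $\psi^{(n-1)}$, apply Proposition~\ref{prop:alternative} to $H_n$, and then Lemma~\ref{lem:folner} with $\varepsilon=1/n$.
Call the resulting refinement $\psi^{(n)}$, and put
\[
\Gamma=F\Big/\bigcup_n\ker\psi^{(n)}.
\]
The group $\Gamma$ is a quotient of each $\psi^{(n)}(F)$.
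So it satisfies the subgroup dichotomy, and any $d-1$ of its elements generate a finite subgroup.
It carries $\varepsilon$-invariant probability measures for all $\varepsilon>0$, so it is amenable by Reiter's criterion.

Since $d\geq2$, each element of $F$ has finite order in some $\psi^{(n)}(F)$.
This order is a power of $p$, because right-angled Artin groups are torsion-free.
Hence $\Gamma$ is a $p$-group.
For $n\geq j$ we have $\ker\psi^{(n)}\leq N(\psi^{(n)})\leq N(\psi^{(j)})$.
So $\Gamma$ maps onto all the finite groups $F/N(\psi^{(j)})$, whose orders increase strictly.

By Proposition~\ref{prop:hji}, $G=\Gamma/\Rad(\Gamma)$ is infinite, residually finite and hereditarily just infinite.
It inherits the other properties from $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In a residually finite group, finite subgroups and subgroups of finite index are closed.
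So $G$ is subgroup separable by (iii), which also shows that its subgroups of infinite index are locally finite.
A maximal subgroup of infinite index would be dense, contrary to Lemma~\ref{lem:closure}.
As the finite quotients of $G$ are $p$-groups, every maximal subgroup has index $p$.

If $d\geq3$, any two elements generate a finite $p$-group, so $G$ is Engel.
It is not nilpotent, because finitely generated nilpotent torsion groups are finite.
\end{proof}

Our construction controls only the finitely generated subgroups of $G$.
It does not decide whether an infinite finitely generated amenable group can have all its proper subgroups finite.

\end{document}
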